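\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\sh}{\mathsf h}
\newcommand{\ba}{\mathbf a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
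\newcommand{\rel}{\mathrm{rel}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Superfluidity of extended anyons]{Superfluidity of the extended anyon gas at high density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ two-dimensional anyons with fixed statistics parameter $\alpha=1-1/q$, where $q\ge2$ is an integer ($q=2$ gives semions). Laughlin predicted in 1988 that such a gas is a superfluid, with statistics as its only interaction. We prove this for extended anyons on a torus, in a high density limit where the radius of the flux tubes may shrink like a small negative power of $N$. The low-lying spectrum is that of free bosons with the dispersion relation of the random phase approximation. If the smearing of the flux leaves long wavelengths unchanged, these bosons are phonons and weak magnetic fields obey London's law. For all the flux profiles we consider, the energy is exactly a periodic parabola in the flux threaded through the torus, with period $2\pi/q$. The proof represents the anyon Hamiltonian exactly as a Gaussian average of free fermion Hamiltonians.
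\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Identical particles in a plane may acquire any phase $e^{i\pi\alpha}$ under exchange. Such anyons can be described as bosons or fermions carrying magnetic flux, and their many-body problem is unsolved even when there is no other interaction. The best known claim about it is due to Laughlin~\cite{Lau}: for $\alpha=1-1/q$ the gas should be a superfluid, and a superconductor if it is charged. The argument was developed by Fetter, Hanna and Laughlin~\cite{FHL} and by Chen, Wilczek, Witten and Halperin~\cite{CWWH}. It combines the average field approximation with a random phase approximation (RPA) for the fluctuations of the statistical field. Trugenberger~\cite{Tru} proposed extended anyons as a setting where this is controlled, and solvable variants with attractive interactions appear in~\cite{GMFRS,Li}. The question has returned with the doping of fractional Chern insulators~\cite{Li}, and there are recent variational studies of the semion gas~\cite{KC,Zha}.

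The mathematical justification of the average field approximation began with Lundholm and Rougerie~\cite{LR}, who treated extended anyons with $\alpha\sim N^{-1}$. In this almost bosonic regime much smaller radii have since been reached, for ground states~\cite{Gir,Vis}, trial states~\cite{ALG} and dynamics~\cite{LT}. Girardot and Rougerie~\cite{GR} treated almost fermionic anyons. For fixed $\alpha$ there are energy bounds~\cite{LSo,LSe,LL}, and a magnetic Thomas--Fermi theory supported by numerics~\cite{LLR}. These works concern leading order energies and densities. Superfluidity is decided at a much finer scale, and to our knowledge it has not been derived rigorously from an anyon Hamiltonian with fixed fractional statistics. We give such a derivation here, for extended anyons at high density.

\subsection{The model}

We set $\hbar=2m=1$ and work on the unit torus, so that $N$ is also the density. Fix an integer $q\ge2$, let $N$ be a multiple of $q$, and put
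$$N_\phi=N/q,\qquad B=2\pi N_\phi .$$
The particles are fermions, each carrying the flux $2\pi/q$. This corresponds to $\alpha=1-1/q$. As in~\cite{LR} the flux is spread over a length $R$. We specify its profile by Fourier coefficients $\chi_k$, $k\in2\pi\Z^2$, which may depend on $N$ and satisfy
\begin{equation}\label{eq:chi}
\chi_0=1,\qquad 0\le\chi_k=\chi_{-k}\le1,\qquad \chi_k=0\ \text{ for }|k|>\Lambda:=R^{-1}\ge2\pi .
\end{equation}
The main example is $\chi_k=\widehat\chi(Rk)$ with $\widehat\chi=1$ near the origin, which is the Chern--Simons field with an ultraviolet cut-off. Suitable non-negative bumps, such as Fej\'er kernels, are also allowed. Point-like anyons would correspond to $\chi\equiv1$. Let $\cK=\{k\ne0:\chi_k>0\}$ and
$$
w(x)=\frac\pi2|x|^2-2\pi\sum_{k\in\cK}\frac{\chi_k}{|k|^2}e^{ik\cdot x},\qquad\text{so that}\quad \Delta w=2\pi\sum_k\chi_ke^{ik\cdot x}.
$$
With $x^\perp=(-x^{(2)},x^{(1)})$ and a smooth periodic external vector potential $\ba$, the Hamiltonian is
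\begin{equation}\label{eq:H}
H_N(\ba)=\sum_{j=1}^N\big(D_j-\ba(x_j)\big)^2,\qquad D_j=-i\nabla_j-\frac1q\sum_{l\ne j}\nabla^\perp w(x_j-x_l).
\end{equation}
There is no scalar interaction and no background field.

On a torus, anyon wave functions have $q$ components~\cite{Ein,IL}. Write $X=(x_1,\dots,x_N)$, $\bar x=N^{-1}\sum_jx_j$ and $r_j=x_j-\bar x$. Our Hilbert space $\cH$ consists of the antisymmetric, locally square integrable $\Psi:\R^{2N}\to\C^q$ with
\begin{equation}\label{eq:bc}
\Psi(x_1,\dots,x_l+e_i,\dots,x_N)=e^{iBe_i^\perp\cdot r_l/2}\,U_i\Psi(X),\qquad i=1,2 .
\end{equation}
Here $e_1,e_2$ are the unit vectors and $U_1,U_2$ are unitary matrices with
\begin{equation}\label{eq:U}
U_1U_2=e^{2\pi i/q}U_2U_1,\qquad U_1^q=U_2^q=\sigma:=(-1)^{N-q}.
\end{equation}
The first relation makes~\eqref{eq:bc} consistent. The second only fixes the origin of constant potentials $\ba$. The operator $H_N(\ba)$ is self-adjoint with discrete spectrum, and we call its lowest eigenvalue $E_N(\ba)$. We write $H_N$ and $E_N$ when $\ba=0$. The momentum $\widehat P=-i\sum_j\nabla_j$ commutes with $H_N$ and takes values in $2\pi\Z^2$. Let $E_{N,1}(P)\le E_{N,2}(P)\le\dots$ be the eigenvalues of $H_N$ with momentum $P$.

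\subsection{Average field approximation}

If the flux tubes are replaced by their average, one obtains free fermions in the constant field $B$. Each Landau level holds $N_\phi$ particles, so exactly $q$ levels are filled. The energy is
$$\sum_{n=0}^{q-1}(2n+1)BN_\phi=2\pi N^2,$$
and there is a gap $2B$ above it. At this level the gas is an insulator.

\subsection{Average field versus random phase}

The insight of~\cite{Lau,FHL,CWWH} is that the fluctuations of the field close this gap. A density wave $\delta\rho$ with wave vector $k$ changes the field by $(2\pi/q)\chi_k\delta\rho$. Filled Landau levels in a field $b$ have density $qb/2\pi$, so they absorb the part $\chi_k\delta\rho$ at no cyclotron cost. If $\chi_k=1$, only the Thomas--Fermi energy $2\pi\int\rho^2$ resists the compression. This suggests a bosonic mode of frequency
\begin{equation}\label{eq:omega}
\omega_k=\sqrt{8\pi N|k|^2+4B^2(1-\chi_k)^2}.
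\end{equation}
For $\chi_k=1$ this is the sound wave of the RPA, with speed $\sqrt{8\pi N}$.

The task resembles the derivation of Bogoliubov's spectrum for bosons~\cite{Sei,DN} and of the RPA for weakly interacting fermions~\cite{BNPSS,CHN}. There are, however, new difficulties.
\begin{itemize}
\item The fluctuations must cancel a gap of order $N$ and leave level spacings of order $\sqrt N$, in a total energy of order $N^2$.
\item The average field state is a poor starting point. Its density modes have variance of order $1$, while the zero-point motion of a phonon has variance of order $\sqrt N$.
\item The interaction contains a three-body term and a term coupling density to current.
\end{itemize}
We therefore do not expand around a fixed state. We write $H_N$, with its centre of mass removed, as an exact Gaussian average of free fermion Hamiltonians in inhomogeneous fields. Each relevant field has a filled-band state protected by the gap $2B$, and the phonons describe the motion along this family of states. Extra collective coordinates go back to Bohm and Pines~\cite{BP}, and were used for Chern--Simons fermions by Shankar and Murthy~\cite{SM}. Our representation can be viewed as a rigorous form of that idea, or as a magnetic version of Onsager's lemma.

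\subsection{Main results}

Let $\mathsf e_1(P)\le\mathsf e_2(P)\le\dots$ list, with multiplicity, the numbers
$$\sum_{k\in\cK}n_k\omega_k\qquad\text{with}\quad n_k\in\{0,1,2,\dots\},\quad\sum_{k\in\cK}n_kk=P .$$
If there are fewer than $i$ of them, set $\mathsf e_i(P)=\infty$. Throughout, $\delta=1/25$.

\begin{theorem}[\textbf{Excitation spectrum}]\label{thm:spec}\mbox{}\\
Fix $q\ge2$. There is $\eta_0>0$ such that the following holds whenever $\chi$ satisfies~\eqref{eq:chi} with
\begin{equation}\label{eq:R}
R\ge N^{-\eta_0}.
\end{equation}
For large $N$ the ground state of $H_N$ is unique and has momentum zero, and
\begin{equation}\label{eq:gse}
E_N=2\pi N^2+\sum_{k\in\cK\cup\{0\}}\Big(\frac{\omega_k}2-B\Big)+O(N^{1/2-\delta}).
\end{equation}
For every fixed $L>0$, uniformly in $i$ and $P$,
\begin{equation}\label{eq:exc}
\min\big\{E_{N,i}(P)-E_N,\,L\sqrt N\big\}=\min\big\{\mathsf e_i(P),\,L\sqrt N\big\}+O(N^{1/2-\delta}).
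\end{equation}
\end{theorem}

In particular, if $\chi_k=1$ for $|k|\le L$, the excitation energies below $L\sqrt N$ are $\sqrt{8\pi N}\sum_kn_k|k|$ to leading order. They are all collective, and they obey Landau's criterion with the speed of sound.

\begin{theorem}[\textbf{Flux quantization}]\label{thm:flux}\mbox{}\\
Assume~\eqref{eq:chi} and~\eqref{eq:R}. For $N$ large enough and every constant $\ba\in\R^2$,
$$E_N(\ba)=E_N+N\dist\Big(\ba,\frac{2\pi}q\Z^2\Big)^2 .$$
\end{theorem}

\begin{theorem}[\textbf{Meissner effect}]\label{thm:meissner}\mbox{}\\
Assume~\eqref{eq:chi} and~\eqref{eq:R}. Let $\ba$ be divergence free, with Fourier support in $\{k\ne0:\chi_k=1\}$ and $\int|\ba|^2\le N^{-1/4}$. Then
$$E_N(\ba)-E_N=\big(1+O(N^{-\delta})\big)\,N\!\int|\ba|^2+O(N^{1/2-\delta}).$$
\end{theorem}

The identity in Theorem~\ref{thm:flux} is exact. Its period is the flux quantum of a condensate of charge $q$. The periodicity alone is a symmetry, and the content of the theorem is the barrier between the minima: the coefficient $N$ says that the superfluid fraction equals one. For free fermions the variation of the energy is $o(N)$. Theorem~\ref{thm:meissner} is London's law, again with the full density as coefficient.

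\begin{remark}[Scope of the results]\mbox{}\\
In units where $R=1$, condition~\eqref{eq:R} lets the volume diverge like a small power of the density, as in~\cite{DN}. We do not optimize $\eta_0$. We do not treat point-like anyons, the thermodynamic limit at fixed density, or off-diagonal long range order. The disc profile of~\cite{LR} is not covered, since its Fourier transform is neither non-negative nor compactly supported.

Profiles with $\chi_k=1$ at small $k$ change sign in position space. For non-negative profiles $1-\chi_k$ is at least of order $R^2$, and the linear part of~\eqref{eq:omega} would only be visible for $R\ll N^{-1/4}$. For them, Theorem~\ref{thm:spec} gives the ground state energy and a gap much larger than $\sqrt N$. Theorem~\ref{thm:flux} holds as stated. \hfill$\Diamond$
\end{remark}

Section~\ref{sec:ham} removes the centre of mass, establishes the Gaussian representation and derives an a priori bound from it. In Section~\ref{sec:limit} we compare the Hamiltonian with a harmonic oscillator and prove the theorems. The one-body estimates are proved in Appendix~\ref{app}.

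\section{The extended anyon Hamiltonian}\label{sec:ham}

From now on $N$ is large and $\eps=N^{-1/20}$. Constants $C$ depend only on $q$ and $L$. We write $Y\lesssim Z$ or $Y=\cO(Z)$ if $|Y|\le C\Lambda^pZ$, with an exponent $p$ independent of $L$. Finitely many exponents occur, and we choose $\eta_0$ so that $\Lambda^p\le N^{1/100}$ for all of them. Note that $|\cK|\lesssim1$.

\subsection{Removing the centre of mass}

The linear part of the vector potential in $D_j$ is $\frac B2r_j^\perp$. We replace it by $\frac B2x_j^\perp$, and set
$$D_j^0=D_j-\tfrac B2\bar x^\perp,\qquad H^0(\ba)=\sum_j\big(D_j^0-\ba(x_j)\big)^2,\qquad H^0=H^0(0).$$
The magnetic translations $\tau_z\psi(x)=e^{-iBz^\perp\cdot x/2}\psi(x+z)$ satisfy $\tau_z\tau_{z'}=e^{iBz^\perp\cdot z'}\tau_{z'}\tau_z$. Let $\mathfrak h$ be the $L^2$ space of scalar functions fixed by $\tau_{e_1}$ and $\tau_{e_2}$. Then $H^0(\ba)$ acts on $\cH^0=\bigwedge^N\mathfrak h$.

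Let $\Phi\in\cH^0$ be the Slater determinant of the $q$ lowest Landau levels, and put $T_z=\tau_z^{\otimes N}$. The unitaries $T_{e_1/N_\phi}$ and $T_{e_2/N_\phi}$ commute with each other and with $H^0$. On each Landau level, the eigenvalues of $\tau_{e_i/N_\phi}$ are the $N_\phi$-th roots of unity, each taken once. Hence $T_{e_i/N_\phi}\Phi=\sigma\Phi$. We split $\cH^0$ into the sectors
$$\cH^0_P=\big\{\Psi:\ T_{e_i/N_\phi}\Psi=\sigma e^{iP_i/N_\phi}\Psi,\ i=1,2\big\},\qquad P\in2\pi\Z^2\ \text{mod}\ 2\pi N_\phi\Z^2,$$
and write $|P|_*=\dist(P,2\pi N_\phi\Z^2)$.

Since $\nabla w$ is odd, $\sum_jD_j=\widehat P$. With $P_B=\widehat P-\frac{NB}2\bar x^\perp$ and $\ba$ constant, this gives
\begin{equation}\label{eq:cm}
H_N(\ba)=\tfrac1N(\widehat P-N\ba)^2+H^\rel,\qquad H^0=\tfrac1NP_B^2+H^\rel .
\end{equation}
Here $H^\rel=\frac1{2N}\sum_{j,l}(D_j-D_l)^2$ acts only on $r=(r_j)_j$. Let $E_i^\rel(P)$ be its eigenvalues on the states of $\cH$ with momentum $P$. The first part of the next lemma is a version of Haldane's decomposition~\cite{Hal}.

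\begin{lemma}[\textbf{Freezing the average field}]\label{lem:cm}\mbox{}\\
{\rm(a)} The eigenvalues of $H^0$ on $\cH_P^0$ are, with multiplicity, $E_i^\rel(P)+(2m+1)B$ for $i\ge1$, $m\ge0$. In particular $E_i^\rel(P)$ depends only on $P$ modulo $2\pi N_\phi\Z^2$.\\
{\rm(b)} For every $\ba$ we have $E_N(\ba)+B\ge\inf_z\inf\operatorname{spec}H^0(\ba(\cdot+z))$.
\end{lemma}

\begin{proof}
(a) In the variables $(\bar x,r)$, the operators $T_z$ act on $\bar x$ alone. Let $\cV$ be the space of functions of $\bar x$ that obey the conditions defining $\cH_P^0$. It describes one particle in the field $NB$ on a torus of side $1/N_\phi$, which carries $q$ flux quanta. Hence $\cV=\bigoplus_m\cV_m$, with $\dim\cV_m=q$ and $P_B^2/N=(2m+1)B$ on $\cV_m$.

The operators $U_i'=e^{iP_i/N}T_{e_i/N}^{-1}$ preserve each $\cV_m$ and satisfy~\eqref{eq:U}. These relations have only one $q$-dimensional unitary representation. So we may identify $\cV_m$ with $\C^q$ in such a way that $U_i'=U_i$.

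View an element of $\cH_P^0$ as a $\cV$-valued function $\psi(r)$. Moving $x_l$ by $e_i$ moves $\bar x$ by $e_i/N$, and moves $r$ to some $r'$. The boundary condition of $\cH^0$ then reads
$$\psi(r')=e^{iBe_i^\perp\cdot r_l/2}e^{-iP_i/N}U_i'\psi(r).$$
On each $\cV_m$ this is the condition that~\eqref{eq:bc} imposes on $e^{iP\cdot\bar x}\psi(r)$. The claim follows from~\eqref{eq:cm}.

(b) Take $P=0$ above. Let $\theta_1,\dots,\theta_q$ be the basis of $\cV_0$ given by the identification, normalized in $L^2([0,1]^2)$. For $\Psi\in\cH$, the function $\Psi^z(X)=\sum_i\theta_i(\bar x)\Psi_i(X+z)$ belongs to $\cH^0$. Here $X+z=(x_j+z)_j$. Moreover
$$
\big(D_j^0-\ba(x_j+z)\big)\Psi^z=\sum_i\theta_i(\bar x)\big[(D_j-\ba(x_j))\Psi_i\big](X+z)+\frac1N\sum_i(P_B\theta_i)(\bar x)\Psi_i(X+z).
$$
Integrate the square over $X$ and $z\in[0,1]^2$, using $X+z$ as a new variable. The $\theta_i$ are orthonormal, and the $P_B\theta_i$ lie in $\cV_1\perp\cV_0$. Therefore $\int\norm{\Psi^z}^2dz=\norm\Psi^2$ and
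\[\int\big\langle\Psi^z,H^0(\ba(\cdot+z))\Psi^z\big\rangle\,dz=\big\langle\Psi,(H_N(\ba)+B)\Psi\big\rangle.\qedhere\]
\end{proof}

\subsection{Gaussian representation}

For each pair $\pm k\in\cK$, let $\varphi_k$ and $\varphi_{-k}$ be the functions $\sqrt{8\pi/q}\,|k|^{-1}\cos(k\cdot x)$ and $\sqrt{8\pi/q}\,|k|^{-1}\sin(k\cdot x)$, in some fixed order. The density modes are
$$t_k(X)=\sum_j\varphi_k(x_j).$$
For $y\in\R^\cK$ we write $y\cdot\varphi=\sum_ky_k\varphi_k$. Products such as $\chi t$ are taken componentwise. Define
$$A_y=\tfrac B2x^\perp-\tfrac12\nabla^\perp(y\cdot\varphi),\qquad b_y=\operatorname{curl}A_y=B-\tfrac12\Delta(y\cdot\varphi),$$
$$W(y)=\frac{q^2}{2\pi}\int(b_y-B)^2=\frac q2\sum_k|k|^2y_k^2 .$$
Then $|y|^2\le W(y)\lesssim|y|^2$ and $N\int|\nabla(y\cdot\varphi)|^2=2B|y|^2$. Let
$$\sh_y=(-i\nabla-A_y)^2\ \text{ on }\mathfrak h,\qquad\HH_y=\sum_j\sh_y^{(j)}\ \text{ on }\cH^0 .$$

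The potentials in Theorem~\ref{thm:meissner} are of the form $\ba_s=-\frac12\nabla^\perp(s\cdot\varphi)$, where $s$ is supported on $\{\chi_k=1\}$ and
\begin{equation}\label{eq:s}
\tfrac B2|s|^2=N\!\int|\ba_s|^2\le N^{3/4}.
\end{equation}
We fix such an $s$. For Theorems~\ref{thm:spec} and~\ref{thm:flux} one only needs $s=0$. By the definition of $w$, and since $\nabla w(0)=0$,
$$D_j^0-\ba_s(x_j)=-i\nabla_j-A_{s+\chi t(X)}(x_j).$$
We now add noise to this field. Write $y=s+\chi t(X)+\sqrt\chi\,\zeta$ and set
$$\Psi_y(X)=G_y(X)\Psi(X),\qquad G_y(X)=\prod_{k\in\cK}(2\pi\chi_k)^{-1/4}e^{-\zeta_k^2/4}.$$
For fixed $X$, the vector $\zeta$ is a standard Gaussian under the probability measure $G_y(X)^2dy$. We denote the corresponding expectation by $\E_X$.

\begin{lemma}[\textbf{Anyons as an average of free fermions}]\label{lem:gauss}\mbox{}\\
For $\Psi$ in the form domain of $H^0$, we have $\int\norm{\Psi_y}^2dy=\norm\Psi^2$ and
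$$\int\langle\Psi_y,\HH_y\Psi_y\rangle\,dy=\Big\langle\Psi,\Big(H^0(\ba_s)+B\sum_{k\in\cK}\chi_k\Big)\Psi\Big\rangle .$$
\end{lemma}

\begin{proof}
Differentiating $G_y$ gives
\begin{equation}\label{eq:DG}
\big(-i\nabla_j-A_y(x_j)\big)\Psi_y=G_y\Big[\big(D_j^0-\ba_s(x_j)\big)\Psi+\tfrac12\Psi\,(\nabla^\perp-i\nabla)(\sqrt\chi\,\zeta\cdot\varphi)(x_j)\Big].
\end{equation}
Take the square and integrate over $y$. The cross term vanishes because $\E_X\zeta=0$. The last term contributes $|\Psi|^2$ times
$$\tfrac12\sum_k\chi_k|\nabla\varphi_k(x_j)|^2=\frac{2\pi}q\sum_k\chi_k .$$
Now sum over $j$.
\end{proof}

\subsection{A priori bound}

As an approximate ground state of $\HH_y$ we use the Slater determinant
$$\Omega_y=Z(y)^{-1/2}e^{y\cdot t/2}\Phi,\qquad Z(y)=\langle\Phi,e^{y\cdot t}\Phi\rangle .$$
Put $Q_y=1-|\Omega_y\rangle\langle\Omega_y|$, $E_y=\langle\Omega_y,\HH_y\Omega_y\rangle$ and $\eps_y=(1+|y|)/N$. The following lemma is proved in Appendix~\ref{app}.

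\begin{lemma}[\textbf{Free fermions in a nearly constant field}]\label{lem:free}\mbox{}\\
Let $|y|\le N^{15/16}$.
\begin{enumerate}
\item[(a)] In the state $\Omega_y$, the vector $t$ has mean $m(y)=y+\cO(\eps_y|y|)$ and covariance matrix $1+\cO(\eps_y)$.
\item[(b)] For $z\in\R^\cK$, the mean of $\sum_j|\nabla(z\cdot\varphi)(x_j)|^2$ is $(2B+\cO(|y|))|z|^2$.
\item[(c)] $E_y=2\pi N^2+W(y)+\cO(\eps_y|y|^2)$, and $\norm{(\HH_y-E_y)\Omega_y}\lesssim|y|$.
\item[(d)] $\HH_y\ge2\pi N^2+(1-\eps)\big(W(y)+2BQ_y\big)$.
\end{enumerate}
\end{lemma}

For larger $y$ a rough semiclassical bound suffices.

\begin{lemma}[\textbf{Free fermions in an arbitrary field}]\label{lem:rough}\mbox{}\\
Let $V_y=q(b_y-B)$. For all $y$,
$$\HH_y-\sum_jV_y(x_j)\ge2\pi N^2-\tfrac14W(y)-\cO(N^{7/4}).$$
\end{lemma}

\begin{proof}
We have $\HH_y\ge0$ and $\norm{V_y}_\infty\lesssim|y|$. So the claim is trivial unless $|y|\lesssim N$, which we now assume. Then $\norm{\nabla b_y}_\infty\lesssim N$.

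Let $g_z$, with $z$ in the torus, be the translates of an $L^2$-normalized smooth bump of radius $\ell=N^{-3/8}$. Localizing with the $g_z$ costs $C\ell^{-2}$ per particle, by the IMS formula. On the support of $g_z$ we have $V_y=V_y(z)+\cO(N\ell)$ and, in a suitable gauge,
$$A_y=\tfrac12b_y(z)(x-z)^\perp+\cO(N\ell^2).$$
Let $\mathsf l_b$ be the Landau Hamiltonian on $\R^2$ with constant field $b$. By Cauchy--Schwarz, on functions with this support,
$$\sh_y-V_y\ge(1-N^{-1/4})\,\mathsf l_{b_y(z)}-V_y(z)-\cO(N^{3/4}).$$
As in~\cite{ELV}, the midpoint rule for a convex function bounds the diagonal of the kernel of the negative part $(\mathsf l_b-\mu)_-$:
$$\frac{|b|}{2\pi}\sum_{n\ge0}\big(\mu-(2n+1)|b|\big)_+\le\frac{\mu^2}{8\pi}.$$
The same bound holds for $b=0$. Hence, for $0\le\gamma\le1$ with $\Tr\gamma=N$,
$$\Tr\gamma(\sh_y-V_y-\mu)\ge-\frac{1}{8\pi(1-N^{-1/4})}\int(\mu+V_y)^2-\cO(N^{7/4}).$$
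Take $\mu=4\pi N$, and use $\int V_y=0$ and $\frac1{8\pi}\int V_y^2=\frac14W(y)$.
\end{proof}

\begin{proposition}[\textbf{A priori bound}]\label{pro:apriori}\mbox{}\\
Let $E_*=2\pi N^2-B\sum_{k\in\cK}\chi_k$. There is $0\le E'\lesssim1$ such that the form $\cE[\Psi]=\langle\Psi,(H^0(\ba_s)-E_*+E')\Psi\rangle$ satisfies
$$
\cE[\Psi]\ge(1-\eps)\int_{|y|\le N^{15/16}}\Big(W\norm{\Psi_y}^2+2B\norm{Q_y\Psi_y}^2\Big)dy+\frac18\int_{|y|>N^{15/16}}W\norm{\Psi_y}^2dy .
$$
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:gauss}, and use Lemma~\ref{lem:free}(d) for $|y|\le N^{15/16}$. For the other $y$, note that $t_k=y_k/\chi_k-(s_k+\zeta_k)/\sqrt{\chi_k}$. Therefore
$$\sum_jV_y(x_j)=\frac q2\sum_k|k|^2y_kt_k\ge\frac12W(y)-\frac q2\Lambda^2\big(|s|^2+|\zeta|^2\big).$$
Add this to Lemma~\ref{lem:rough}. The error $\cO(N^{7/4})$ is at most $W/8$, because $W\ge N^{15/8}$. The last term contributes $\cO(1)\norm\Psi^2$, because $|s|\le1$ and $\E_X|\zeta|^2=|\cK|$.
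\end{proof}

\section{High density limit}\label{sec:limit}

\subsection{Preliminaries}\mbox{}

\medskip
\noindent\textbf{The effective oscillator.} On $L^2(\R^\cK)$ define
$$\kappa_k=\frac{1-\chi_k}{2\chi_k},\qquad\cD=\nabla+\kappa y,\qquad\sK=2B\,\cD^*\!\cdot\cD+W(y).$$
This is a harmonic oscillator with frequencies $\widetilde\omega_k=(8\pi N|k|^2+16B^2\kappa_k^2)^{1/2}$. We denote its eigenvalues by $\mu_1<\mu_2\le\dots$. The ground state and its energy are
\begin{equation}\label{eq:v1}
v_1\propto\exp\Big(-\sum_k\frac{\widetilde\omega_k}{8B}y_k^2\Big),\qquad\mu_1=\sum_k\Big(\frac{\widetilde\omega_k}2-2B\kappa_k\Big)\lesssim\sqrt N .
\end{equation}

We compare with~\eqref{eq:omega}. First, $\omega_k\le\widetilde\omega_k\le\omega_k/\chi_k$. Hence $\widetilde\omega_k=\omega_k+O(1)$ whenever $\omega_k\le C\sqrt N$. Second, the function $F(x)=\sqrt{x^2+8\pi N|k|^2}-x$ satisfies $\chi_kF(x)\le F(x/\chi_k)\le F(x)$ and $xF(x)\le4\pi N|k|^2$. At $x=2B(1-\chi_k)$ this gives $|F(x)-F(x/\chi_k)|\le q|k|^2$. Thus
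\begin{equation}\label{eq:mu1}
E_*+\mu_1=2\pi N^2+\sum_{k\in\cK}\Big(\frac{\omega_k}2-B\Big)+\cO(1).
\end{equation}

\medskip
\noindent\textbf{Momentum.} Define $R_z$ by $(y\cdot\varphi)(\cdot+z)=(R_zy)\cdot\varphi$. It rotates each plane $(y_k,y_{-k})$ by the angle $\pm k\cdot z$. Define $\sP$ by $e^{iz\cdot\sP}v=v\circ R_{-z}$. The joint eigenvalues of $(\sK,\sP)$ are
$$\Big(\mu_1+\sum_kn_k\widetilde\omega_k,\ \sum_kn_kk\Big).$$
Let $\mu_i(P)$ be the $i$-th eigenvalue of $\sK$ on the subspace where $\sP\equiv P$ modulo $2\pi N_\phi\Z^2$, or $\infty$ if there is none. Let $\lambda_i(P)$ be the $i$-th eigenvalue of $H^0-E_*$ on $\cH_P^0$.

\medskip
\noindent\textbf{The collective wave function.} To $\Psi\in\cH^0$ we associate the smooth function
$$u(y)=\langle\Omega_y,\Psi_y\rangle,\qquad\text{so that}\quad\norm{\Psi_y}^2=|u(y)|^2+\norm{Q_y\Psi_y}^2 .$$
Suppose $s=0$ and $z=e_i/N_\phi$. Then $T_z\Omega_y=\sigma\Omega_{R_zy}$ and $T_z\Psi_y=(T_z\Psi)_{R_zy}$. So if $\Psi\in\cH_P^0$, then $u$ lies in the subspace $\sP\equiv P$.

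The next lemma shows that $u$ can only vary at the price of exciting fermions across the gap. Its proof is the argument behind the Cram\'er--Rao inequality.

\begin{lemma}[\textbf{Kinetic energy of the field}]\label{lem:CR}\mbox{}\\
For $|y|\le N^{15/16}$,
$$\big|(\cD-s/2)u(y)\big|\le(1+\eps)\norm{Q_y\Psi_y}+\cO(\eps_y|y|)\,|u(y)| .$$
\end{lemma}

\begin{proof}
We have
$$\partial_k\Omega_y=\tfrac12(t_k-m_k)\Omega_y,\qquad\partial_k\Psi_y=\tfrac12\big(t_k-(y_k-s_k)/\chi_k\big)\Psi_y .$$
Since $s_k/\chi_k=s_k$ and $(t_k-m_k)\Omega_y\perp\Omega_y$, it follows that
$$\big(\partial_k+\kappa_ky_k-s_k/2\big)u=\big\langle(t_k-m_k)\Omega_y,\,Q_y\Psi_y\big\rangle+\tfrac12(m_k-y_k)u .$$
The Gram matrix of the vectors $(t_k-m_k)\Omega_y$ is the covariance matrix of $t$. Bessel's inequality and Lemma~\ref{lem:free}(a) conclude the proof.
\end{proof}

\subsection{Energy lower bounds}

Let $\vartheta_\varrho$ be a smooth radial function on $\R^\cK$ with values in $[0,1]$. We take it equal to $1$ for $|y|\le\varrho/2$ and to $0$ for $|y|\ge\varrho$, with $|\nabla\vartheta_\varrho|\le C/\varrho$.

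\begin{proposition}[\textbf{Lower bounds}]\label{pro:lower}\mbox{}
\begin{enumerate}
\item[(a)] If $\lambda_i(P)\le N^{3/4}$, then $\mu_i(P)\le(1+C\eps)\lambda_i(P)+\cO(1)$.
\item[(b)] $H^0(\ba_s)-E_*\ge(1-C\eps)\big(\mu_1+N\int|\ba_s|^2\big)-\cO(1)$.
\item[(c)] If $|P|_*\ge N^{2/3}$, then $\lambda_1(P)\ge1.9\,B$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Proof of (a) and (b).} Let $\varrho=N^{2/5}$ and $v=\vartheta_\varrho u$. We have $|\nabla\vartheta_\varrho|\le CN^{-4/5}|y|$. So Lemma~\ref{lem:CR} gives, for $|y|\le\varrho$,
$$|(\cD-s/2)v|\le(1+\eps)\norm{Q_y\Psi_y}+\cO(N^{-3/5})|y||u| .$$
Since $N^{-1/5}\eps^{-1}=\eps^3$, Cauchy--Schwarz yields
$$2B|(\cD-s/2)v|^2\le(1+C\eps)\,2B\norm{Q_y\Psi_y}^2+C\eps W|u|^2 .$$
Add $W|v|^2$ and integrate. On the left the cross term integrates to zero, because $\kappa_ks_k=0$. By Proposition~\ref{pro:apriori},
\begin{equation}\label{eq:Kv}
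\langle v,\sK v\rangle+\tfrac B2|s|^2\norm v^2\le(1+C\eps)\,\cE[\Psi].
\end{equation}
The same proposition gives
\begin{equation}\label{eq:normv}
\norm\Psi^2-\norm v^2\le\int_{|y|>\varrho/2}\norm{\Psi_y}^2dy+\int_{|y|\le\varrho/2}\norm{Q_y\Psi_y}^2dy\le CN^{-4/5}\cE[\Psi].
\end{equation}
Hence $\norm v^2\ge(1-C\eps)\norm\Psi^2$ whenever $\cE[\Psi]\le2N^{3/4}\norm\Psi^2$.

For (a), take $s=0$ and let $\Psi$ range over the span of the first $i$ eigenvectors in $\cH_P^0$. The linear map $\Psi\mapsto v$ is then injective and lands in the subspace $\sP\equiv P$. Now use~\eqref{eq:Kv} and the min-max principle.

For (b), let $\Psi$ be normalized. If $\cE[\Psi]\le2N^{3/4}$, combine~\eqref{eq:Kv}, \eqref{eq:normv} and~\eqref{eq:s}. Otherwise there is nothing to prove.

\medskip
\noindent\textbf{Proof of (c).} Now take $s=0$, $\varrho=N^{11/20}$ and $v=\vartheta_\varrho u$, with $\Psi\in\cH_P^0$ normalized. The components of $\sP$ are derivatives along vector fields of length $\cO(|y|)$. These fields are orthogonal to $\kappa y$ and to $\nabla\vartheta_\varrho$. So Lemma~\ref{lem:CR} gives
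$$|\sP v|\lesssim\varrho\,\vartheta_\varrho|\cD u|\lesssim\varrho N^{1/10}\norm{\Psi_y}.$$
Since $\norm{\sP v}\ge|P|_*\norm v$, we find $\norm v^2\lesssim N^{-1/30}$. For $|y|>\varrho/2$ we have $W/8\ge2B$. Proposition~\ref{pro:apriori} therefore gives
\[\cE[\Psi]\ge(1-\eps)\,2B\Big(1-\int_{|y|\le\varrho/2}|u|^2\Big)\ge(1-\eps)\,2B\big(1-\norm v^2\big).\qedhere\]
\end{proof}

\subsection{Energy upper bound}

Here $s=0$. Our trial states are products of $\Phi$ with a function of the density modes, in the spirit of~\cite{Lau,Jai}. We use two standard facts~\cite[Theorems 3.20 and 5.5]{BLM}. For a function $F$ of a standard Gaussian vector, $\operatorname{Var}F\le\E|\nabla F|^2$. If $F$ is $1$-Lipschitz, then $\E e^{c(F-\E F)}\le e^{c^2/2}$ for all real $c$.

\begin{proposition}[\textbf{Upper bound}]\label{pro:upper}\mbox{}\\
Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $H^0-E_*$ on $\cH^0$. If $\mu_n\le\mu_1+(L+1)\sqrt N$, then
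$$\sum_{i=1}^n\lambda_i\le\sum_{i=1}^n\mu_i+\cO(N^{2/5}).$$
\end{proposition}

\begin{proof}
Since $\widetilde\omega_k\ge\sqrt{8\pi N}|k|$, we have $n\le C$. Choose real orthonormal eigenfunctions $v_i=p_iv_1$ of $\sK$, where the $p_i$ are products of Hermite polynomials. Their degrees are bounded, so $\int p_i^4v_1^2\le C$.

\medskip
\noindent\textbf{Step 1: trial states.} Let $\Psi_0=\prod_k(2\pi\chi_k)^{1/4}e^{\chi_kt_k^2/4}\,\Phi$. Completing the square gives
$$G_y\Psi_0=\sqrt{\nu(y)}\,\Omega_y,\qquad\nu(y)=Z(y)\,e^{-\sum_ky_k^2/2\chi_k}.$$
So the measure
$$d\fm=|\Psi_0(X)|^2G_y(X)^2\,dX\,dy=\nu(y)\,|\Omega_y(X)|^2\,dX\,dy$$
can be conditioned on either variable. We write $d\nu=\nu(y)dy$. Put $\varrho=N^{3/10}$ and $\vartheta=\vartheta_\varrho$. Since $\nabla\log Z=m$, Lemma~\ref{lem:free}(a) gives
\begin{equation}\label{eq:nu}
\nu(y)=\big(1+\cO(N^{-1/10})\big)e^{-\sum_k\kappa_ky_k^2}\qquad\text{for }|y|\le3\varrho .
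\end{equation}
For a normalized $v$ in the real span of $v_1,\dots,v_n$, define
$$g=\vartheta v\,e^{\sum_k\kappa_ky_k^2/2},\qquad f(X)=\E_X\big[g(y)\,\mathbf 1_{|\zeta|\le\varrho}\big],\qquad\Psi^v=f\Psi_0 .$$
Then $\nabla g=e^{\sum_k\kappa_ky_k^2/2}\,\cD(\vartheta v)$. The function $f$ is real and smooth, and it vanishes unless $|\chi t|\le2\varrho$. Note also the Gaussian tail bound
\begin{equation}\label{eq:tail}
\E_X\big[(1+|\zeta|^2)\mathbf 1_{|\zeta|>\varrho}\big]\le e^{-\sqrt N}.
\end{equation}

From $\langle v,\sK v\rangle\lesssim\sqrt N$ we get $\int|y|^2v^2\lesssim\sqrt N$ and $\norm{\cD v}^2\lesssim N^{-1/2}$. Together with~\eqref{eq:nu}, this gives
$$\int g^2d\nu=1+\cO(N^{-1/10}),\qquad\int|\nabla g|^2d\nu\lesssim N^{-1/2}.$$
The Gaussian Poincar\'e inequality gives $0\le\E_Xg^2-(\E_Xg)^2\le\E_X|\nabla g|^2$. By~\eqref{eq:tail}, $|f-\E_Xg|^2\le e^{-\sqrt N}\E_Xg^2$. Hence
\begin{equation}\label{eq:gram}
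\norm{\Psi^v}^2=\int f^2d\fm=1+\cO(N^{-1/10}).
\end{equation}

\medskip
\noindent\textbf{Step 2: energy.} Take $v=v_i$ and $\Psi=\Psi^v$. By Lemma~\ref{lem:gauss},
$$\langle\Psi,(H^0-E_*)\Psi\rangle=\int\langle\Psi_y,(\HH_y-2\pi N^2)\Psi_y\rangle\,dy .$$
On the support of $f$, the condition $|y|>3\varrho$ forces $|\zeta|>\varrho$. By~\eqref{eq:DG} and~\eqref{eq:tail}, this region contributes at most $Ce^{-\sqrt N}(\langle\Psi,H^0\Psi\rangle+N^2)$. This can be absorbed in the left side at a cost $O(1)$.

For $|y|\le3\varrho$ we use $\Psi_y=\sqrt\nu f\Omega_y$. Since $f$ is real, the IMS formula gives
$$\langle f\Omega_y,\HH_yf\Omega_y\rangle=\int\big(|\nabla f|^2+E_yf^2\big)|\Omega_y|^2+\operatorname{Re}\big\langle f^2\Omega_y,(\HH_y-E_y)\Omega_y\big\rangle .$$
By Lemma~\ref{lem:free}(c), we conclude that
\begin{equation}\label{eq:three}
\langle\Psi,(H^0-E_*)\Psi\rangle\le\int|\nabla f|^2d\fm+\int W(y)f^2d\fm+\cO(1)\int_{|y|\le3\varrho}|y|\,\norm{f^2\Omega_y}\,d\nu+\cO(1).
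\end{equation}

For the first term, note that $\nabla_jf=\E_X\big[\mathbf 1_{|\zeta|\le\varrho}\nabla(z\cdot\varphi)(x_j)\big]$ with $z=\chi\nabla g(y)$. Apply Jensen's inequality, condition on $y$, and use Lemma~\ref{lem:free}(b). This gives
$$\int|\nabla f|^2d\fm\le\big(2B+\cO(\varrho)\big)\int|\nabla g|^2d\nu .$$

For the second term, $\E_XW(y)=W(\chi t)+\cO(1)$. Since $W^{1/2}$ is a norm and $\chi t=y-\sqrt\chi\zeta$,
$$W(\chi t)^{1/2}|f|\le(\E_XWg^2)^{1/2}+\cO(1)(\E_Xg^2)^{1/2}.$$
Hence $\int Wf^2d\fm\le\int Wg^2d\nu+\cO(N^{1/4})$.

For the third term, consider $\log v_1+\sum_k\kappa_ky_k^2/2$. By~\eqref{eq:v1} its gradient is $\cO(N^{-1/2}|y|)$, so it is $1$-Lipschitz on $\{|y|\le3\varrho\}$. Let $F$ be a $1$-Lipschitz extension to $\R^\cK$. H\"older's inequality and Gaussian concentration give
$$f^4\,\E_Xe^{-2F}\le\E_X\big[g^4e^{-2F}\big]\,\big(\E_Xe^{2F/3}\big)^3\,\E_Xe^{-2F}\le C\,\E_X\big[g^4e^{-2F}\big].$$
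So $\int f^4e^{-2F}d\fm\le C\int p_i^4v_1^2\le C$. By Cauchy--Schwarz, the integral in the third term is at most
$$C\Big(\int_{|y|\le3\varrho}|y|^2e^{2F}d\nu\Big)^{1/2}\le C\Big(\int|y|^2v_1^2\Big)^{1/2}\lesssim N^{1/4}.$$

Insert these bounds in~\eqref{eq:three} and use~\eqref{eq:nu}. The IMS formula for $\sK$ gives $\langle\vartheta v_i,\sK\vartheta v_i\rangle\le\mu_i+CB\varrho^{-2}$. We obtain
$$\langle\Psi^{v_i},(H^0-E_*)\Psi^{v_i}\rangle\le\mu_i+\cO(N^{2/5}).$$

\medskip
\noindent\textbf{Step 3: sum of eigenvalues.} The Gram matrix of the $\Psi^{v_i}$ is real. By~\eqref{eq:gram} it equals $1+\cO(N^{-1/10})$. The operator $H^0-E_*+E'$ is non-negative by Proposition~\ref{pro:apriori}. The sum of its first $n$ eigenvalues is at most the trace of its compression to the span of the $\Psi^{v_i}$. That trace is at most $(1+\cO(N^{-1/10}))\sum_i\cE[\Psi^{v_i}]$, which proves the claim.
\end{proof}

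\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
The number of eigenvalues of $\sK$ below $\mu_1+(L+1)\sqrt N$ is bounded. So the interval $\mu_1+[L,L+1]\sqrt N$ contains a subinterval of length $\sqrt N/C$ that is free of eigenvalues. Let $n$ be the number of eigenvalues below this subinterval.

The lowest $n$ eigenvalues of $H^0-E_*$ are the $\lambda_i(P)$ with $(i,P)$ in some index set $I$. By Propositions~\ref{pro:apriori} and~\ref{pro:upper}, they are all $\cO(\sqrt N)$. Proposition~\ref{pro:lower}(a) then gives
\begin{equation}\label{eq:term}
\mu_i(P)\le\lambda_i(P)+\cO(N^{9/20})\qquad\text{for }(i,P)\in I .
\end{equation}
Summing and using Proposition~\ref{pro:upper}, we get $\sum_I\mu_i(P)\le\sum_{i\le n}\mu_i+\cO(N^{9/20})$. Because of the gap above $\mu_n$, the set $I$ must label precisely the lowest $n$ eigenvalues of $\sK$. Comparing the sums again shows that each inequality~\eqref{eq:term} is an equality up to $\cO(N^{9/20})$. For $(i,P)\notin I$ we use Proposition~\ref{pro:lower}(a) alone. Altogether, for all $i$ and $P$,
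\begin{equation}\label{eq:lm}
\min\big\{\lambda_i(P)-\mu_1,L\sqrt N\big\}=\min\big\{\mu_i(P)-\mu_1,L\sqrt N\big\}+\cO(N^{9/20}).
\end{equation}

The eigenvalues with $m\ge1$ in Lemma~\ref{lem:cm}(a) exceed $E_*+2B-\cO(1)$. So we may replace $\lambda_i(P)$ by $E_i^\rel(P)+B-E_*$ in~\eqref{eq:lm}. By~\eqref{eq:cm}, $E_{N,i}(P)=E_i^\rel(P)+|P|^2/N$. Since $\mu_2-\mu_1\ge\sqrt N$, the ground state is unique and has $P=0$, and
\begin{equation}\label{eq:EN}
E_N=E_1^\rel(0)=E_*-B+\mu_1+\cO(N^{9/20}).
\end{equation}
With~\eqref{eq:mu1} and $\omega_0=0$ this gives~\eqref{eq:gse}, because $\cO(N^{9/20})=O(N^{1/2-\delta})$.

It remains to deduce~\eqref{eq:exc}. If $|P|\ge N^{4/5}$, both minima there equal $L\sqrt N$. Otherwise, oscillator states with $\sP\equiv P$ but $\sP\ne P$ have energy at least $N^{3/2}/C$. Hence
$$\min\{\mu_i(P)-\mu_1,L\sqrt N\}=\min\{\mathsf e_i(P),L\sqrt N\}+O(1).$$
These minima can be smaller than $L\sqrt N$ only if $|P|\le L$, and then $|P|^2/N$ is negligible.
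\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flux}]
We claim that for all $P$,
\begin{equation}\label{eq:landau}
E_1^\rel(P)-E_N=\lambda_1(P)-\lambda_1(0)\ge\min\{5|P|_*,\,1.8\,B\}.
\end{equation}
Recall that $\lambda_1(0)=\mu_1+\cO(N^{9/20})$. For $|P|_*\ge N^{2/3}$ the claim follows from Proposition~\ref{pro:lower}(c). For $0<|P|_*<N^{2/3}$ we have $\mu_1(P)\ge\mu_1+\sqrt{8\pi N}|P|_*$. Proposition~\ref{pro:lower}(a) then gives
$$\lambda_1(P)-\lambda_1(0)\ge\min\big\{\sqrt N|P|_*,\tfrac12N^{3/4}\big\}\ge5|P|_* .$$

Let $d=\dist(\ba,\frac{2\pi}q\Z^2)\le\sqrt2\pi/q$. Then $|P-N\ba|\ge Nd-|P|_*$, and so
$$\tfrac1N|P-N\ba|^2\ge Nd^2-\min\{2d|P|_*,\,Nd^2\}.$$
Since $q\ge2$, we have $2d<5$ and $Nd^2\le\pi B/q<1.8\,B$. By~\eqref{eq:cm} and~\eqref{eq:landau}, it follows that $H_N(\ba)\ge E_N+Nd^2$. Equality holds when $P$ is the point of $2\pi N_\phi\Z^2$ nearest to $N\ba$.
\end{proof}

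\begin{proof}[Proof of Theorem~\ref{thm:meissner}]
The ground state of $H_N$ is translation invariant, so its density and current are constant. Using it as a trial state gives $E_N(\ba)\le E_N+N\int|\ba|^2$, since $\int\ba=0$. Every translate of $\ba$ is of the form $\ba_s$ with the same $|s|$. So Lemma~\ref{lem:cm}(b) and Proposition~\ref{pro:lower}(b) give
$$E_N(\ba)\ge E_*-B+(1-C\eps)\Big(\mu_1+N\!\int|\ba|^2\Big)-\cO(1).$$
We conclude by~\eqref{eq:EN}.
\end{proof}

\appendix
\section{Properties of filled Landau levels}\label{app}

We prove Lemma~\ref{lem:free}. Fix $|y|\le N^{15/16}$ and drop it from the notation. Put $\beta=\norm{b-B}_\infty\lesssim|y|$. Let $\mathsf D=-i\nabla-A_y$ and $a=\mathsf D_1+i\mathsf D_2$. As in the Aharonov--Casher argument~\cite{AC},
$$\sh=a^*a+b,\qquad[a,a^*]=2b,\qquad a=e^{y\cdot\varphi/2}a_0\,e^{-y\cdot\varphi/2},$$
where $a_0$ is the lowering operator for the constant field. Let $\Pi_n$ be the orthogonal projection onto $\ker a^n$, for $n\le q$. This space is $e^{y\cdot\varphi/2}$ times the span of the $n$ lowest Landau levels. So $\Pi_n$ has rank $nN_\phi$, and $\Omega_y$ is the Slater determinant of $\Pi_q$.

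For a function $f$, write $f'=[a,f]=-i(\partial_1+i\partial_2)f$, and let $f^{(m)}$ denote the iterates. Then
\begin{equation}\label{eq:leibniz}
a^nf=\sum_{m=0}^n\binom nmf^{(m)}a^{n-m},\qquad a^na^*=a^*a^n+2\sum_{m=0}^{n-1}\binom n{m+1}b^{(m)}a^{n-1-m}.
\end{equation}
Below, $f$ is a real trigonometric polynomial with $\norm f_\infty\le1$ and frequencies $|k|\le2\Lambda$. By Bernstein's inequality, each derivative of $f$ or of $b-B$ costs a factor $C\Lambda\le\sqrt B$. We write $\norm\cdot_2$ for the Hilbert--Schmidt norm.

\begin{lemma}[\textbf{Ladder estimates}]\label{lem:ladder}\mbox{}\\
On $\ker a^n$ we have $\sh\le(2n-1)(B+\beta)$ in the sense of forms. Moreover
\begin{gather}
\norm{\Pi_n^\perp f\Pi_n}_2\lesssim1,\qquad\norm{\Pi_n^\perp\sh\Pi_n}_2\lesssim|y|,\qquad\norm{\Pi_{n+1}^\perp a^*\Pi_n}_2\lesssim|y|/\sqrt N,\label{eq:HS}\\
\norm{\Pi_n^\perp([\sh,f]-2Bf)\Pi_n}_2\lesssim\sqrt N+|y| .\label{eq:kohn}
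\end{gather}
\end{lemma}

\begin{proof}
Let $u\in\ker a^n$ be normalized, and put $v=au\in\ker a^{n-1}$. Then
$$\norm v^2=\langle u,a^*v\rangle\le\big(\norm{av}^2+2(B+\beta)\norm v^2\big)^{1/2}.$$
By induction on $n$ we get $\norm{au}^2\le2(n-1)(B+\beta)$, which is the first claim. It follows that $\norm{a^mu}\le CB^{m/2}$ and $\norm{a^*a^mu}\le CB^{(m+1)/2}$.

Since $aa^*\ge2(B-\beta)\ge B$, the operator $a$ has the right inverse $S=a^*(aa^*)^{-1}$, with $\norm S\le B^{-1/2}$. For smooth $\psi$ we have $\psi-S^na^n\psi\in\ker a^n$. Hence
\begin{equation}\label{eq:dist}
\norm{\Pi_n^\perp\psi}\le B^{-n/2}\norm{a^n\psi}.
\end{equation}

Now use~\eqref{eq:leibniz} and $a^nu=0$. In each of the three expressions below, every non-zero term contains a derivative of $f$ or of $b$. Thus
$$\norm{a^nfu}\lesssim B^{(n-1)/2},\qquad\norm{a^n\sh u}+\norm{a^{n+1}a^*u}\lesssim|y|B^{(n-1)/2}.$$
With~\eqref{eq:dist} and $\operatorname{rank}\Pi_n\le N$, this proves~\eqref{eq:HS}.

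Finally, $[\sh,f]=a^*f'-\overline{f'}a$. Up to errors of norm $\cO(B^{n/2})$, \eqref{eq:leibniz} gives
$$a^na^*f'u\approx2nb\,f'a^{n-1}u,\qquad a^n\overline{f'}au\approx0,\qquad2Ba^nfu\approx2nB\,f'a^{n-1}u .$$
So $\norm{a^n([\sh,f]-2Bf)u}\lesssim B^{n/2}+|y|B^{(n-1)/2}$, and~\eqref{eq:kohn} follows from~\eqref{eq:dist}.
\end{proof}

The operators $a^*a$ and $aa^*=a^*a+2b$ have the same non-zero eigenvalues, and $\dim\ker a=N_\phi$. By min-max and induction on $m$, the eigenvalues of $\sh$ with index in $(mN_\phi,(m+1)N_\phi]$ lie within $(2m+1)\beta$ of $(2m+1)B$.

Write $\Pi=\Pi_n$ and $\sh^{\rm d}=\Pi\sh\Pi+\Pi^\perp\sh\Pi^\perp$. By~\eqref{eq:HS}, the eigenvalues of $\sh^{\rm d}$ differ from those of $\sh$ by $\cO(|y|)$. By the first claim of Lemma~\ref{lem:ladder}, the block $\Pi\sh\Pi$ carries the clusters $m\le n-1$. So the block $\Pi^\perp\sh\Pi^\perp$ carries the clusters $m\ge n$. Consequently:
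\begin{equation}\label{eq:diff}
\begin{gathered}\text{an eigenvalue of the second block minus an eigenvalue of the first}\\\text{is either }2B+\cO(|y|)\text{ or at least }3B .\end{gathered}
\end{equation}

The quantity $\mathcal C(f,f)=\norm{\Pi^\perp f\Pi}_2^2$ is the variance of $\sum_jf(x_j)$ in the Slater determinant of $\Pi$. We compute it from the $f$-sum rule. The estimate~\eqref{eq:kohn} plays the role of Kohn's theorem~\cite{Koh}.

\begin{lemma}[\textbf{Density and density fluctuations}]\label{lem:dens}\mbox{}\\
We have
\begin{equation}\label{eq:crude}
\Tr\Pi_nf=nN_\phi\int f+\cO(|y|).
\end{equation}
If the frequencies of $f$ satisfy $|k|\le\Lambda$, then
\begin{equation}\label{eq:fine}
\mathcal C(f,f)=\frac n{4\pi}\int|\nabla f|^2+\cO(\eps_y),\qquad\Tr\Pi_nf=\frac n{2\pi}\int bf+\cO(\eps_y|y|).
\end{equation}
\end{lemma}

\begin{proof}
At $y=0$ the density of $\Pi$ is $N_\phi^{-1}\Z^2$-periodic, so $\Tr\Pi f=nN_\phi\int f$. Along the segment $\tau y$, $0\le\tau\le1$, the Slater determinant is multiplied by $e^{\tau\sum_j(y\cdot\varphi)(x_j)/2}$ and renormalized. Therefore
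\begin{equation}\label{eq:resp}
\frac d{d\tau}\Tr\Pi f=\mathcal C(f,y\cdot\varphi).
\end{equation}
The right side is $\cO(|y|)$ by~\eqref{eq:HS}, which proves~\eqref{eq:crude}.

Now let $T=\Pi^\perp f\Pi$. Let $\cL$ be the self-adjoint operator $T\mapsto\sh^{\rm d}T-T\sh^{\rm d}$ on Hilbert--Schmidt maps from the range of $\Pi$ to that of $\Pi^\perp$. The IMS formula gives
$$\Tr\Pi f\sh f\Pi-\operatorname{Re}\Tr\Pi f^2\sh\Pi=\Tr\Pi|\nabla f|^2 .$$
Replace $\sh$ by $\sh^{\rm d}$ on the left. By~\eqref{eq:HS}, applied to $f$ and $f^2$, this changes the left side by $\cO(|y|)$. It also turns the left side into $\langle T,\cL T\rangle$. Using~\eqref{eq:crude} on the right, we get
$$\langle T,\cL T\rangle=nN_\phi\int|\nabla f|^2+\cO(|y|).$$
Next, $\cL T=\Pi^\perp[\sh^{\rm d},f]\Pi$. So~\eqref{eq:kohn} and~\eqref{eq:HS} give $\norm{(\cL-2B)T}_2\lesssim\sqrt N+|y|$. By~\eqref{eq:diff}, we have $|\cL-2B|\le\cO(|y|)+(\cL-2B)^2/B$. Hence
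$$\big|\langle T,\cL T\rangle-2B\norm T_2^2\big|\lesssim1+|y| .$$
Dividing by $2B=4\pi N_\phi$ proves the first formula in~\eqref{eq:fine}. To obtain the second, polarize the first, insert it in~\eqref{eq:resp} and integrate over $\tau$. Then use $b-B=-\frac12\Delta(y\cdot\varphi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
Parts (a) and (b) follow from Lemma~\ref{lem:dens} with $n=q$, because $\frac q{4\pi}\int\nabla\varphi_k\cdot\nabla\varphi_l=\delta_{kl}$.

For (c), note that $a$ maps $\ker a^{n+1}$ into $\ker a^n$. So~\eqref{eq:HS} gives
$$\Tr\Pi_{n+1}a^*a=\norm{\Pi_{n+1}a^*\Pi_n}_2^2=\Tr\Pi_n(a^*a+2b)+\cO(|y|^2/N).$$
We iterate this, starting from $a\Pi_1=0$, and apply~\eqref{eq:fine} to $b-B$. The result is
$$E_y=\Tr\Pi_qb+2\sum_{n=1}^{q-1}\Tr\Pi_nb+\cO(|y|^2/N)=\frac{q^2}{2\pi}\int b^2+\cO(\eps_y|y|^2).$$
The main term equals $2\pi N^2+W(y)$. Moreover $\norm{(\HH_y-E_y)\Omega_y}=\norm{\Pi_q^\perp\sh\Pi_q}_2\lesssim|y|$.

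For (d), take $\Pi=\Pi_q$. By Cauchy--Schwarz,
$$\sh\ge\sh^{\rm d}-N^{15/16}\Pi^\perp-N^{-15/16}\Pi\sh\Pi^\perp\sh\Pi .$$
Let $\gamma$ be the one-body density matrix of a normalized state in $\cH^0$. Then $0\le\gamma\le1$ and $\Tr\Pi(1-\gamma)=\Tr\Pi^\perp\gamma$. By~\eqref{eq:diff},
$$\Tr\sh^{\rm d}\gamma-E_y=\Tr\sh^{\rm d}\Pi^\perp\gamma\Pi^\perp-\Tr\sh^{\rm d}\Pi(1-\gamma)\Pi\ge\big(2B-\cO(|y|)\big)\Tr\Pi^\perp\gamma .$$
Since $\sum_j(\Pi^\perp)^{(j)}\ge Q_y$ on $\cH^0$, we arrive at
$$\HH_y\ge E_y+\big(2B-\cO(N^{15/16})\big)Q_y-\cO\big(N^{-15/16}|y|^2\big).$$
Together with (c), this proves (d).
\end{proof}

\end{document}
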